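# A counterexample to rate-independence of ergodicity for stochastic Ising models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many spin-flip dynamics are reversible for the same Ising potential, and it is an old question whether one of them can be ergodic while another is not. The known criteria all point towards a negative answer, but each needs monotonicity, strong spatial mixing or low dimension. We show that the answer is positive. On $\mathbb Z^d$ with $d$ large, we construct a bounded, finite-range ferromagnet whose interaction graph has only finite components, so that its Gibbs measure is unique and its heat-bath dynamics is ergodic. We then multiply the flip rates by local factors which preserve detailed balance, are arbitrarily close to one, and tend to one at infinity. The new dynamics has a second stationary measure. The proof passes a periodic signal from infinity to the origin through finite spin systems, and controls their feedback by a recursion for relative entropies.

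## 1 INTRODUCTION

Stochastic Ising models describe the relaxation of a magnet towards equilibrium (Glauber, 1963), and they are the prototype of single-site Markov chain Monte Carlo. A potential does not determine such a model. Detailed balance fixes the ratio between the rates of a flip and of its reversal, and leaves their common speed free. On a finite graph this freedom has no effect on the limit law. On an infinite lattice it raises a question which goes back to the early theory (see Liggett, 1985, Chapter IV): *if one stochastic Ising model for a potential is ergodic, must all the others be?*

Earlier results fall into three groups. The first uses monotonicity: an attractive model is ergodic exactly when its Gibbs measure is unique (Liggett, 1985). The second uses functional inequalities: strong spatial mixing gives a logarithmic Sobolev inequality, which survives bounded changes of the rates and implies ergodicity (Stroock and Zegarliński, 1992; Martinelli and Olivieri, 1994). In the same direction, Marcovici and Taati (2026) prove rapid convergence for positive-rate systems with a stationary Bernoulli measure. The third group uses free energy. Holley (1971) showed that translation-invariant stationary measures of translation-invariant models are Gibbs. In dimensions one and two, Holley and Stroock (1977) removed translation invariance, and Jahnel and Köppl (2025) excluded time-periodic behaviour. In each case the conclusion is the same for all the rates covered.

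Evidence in the other direction comes from outside this class of models. Lyons (1987) showed that a bounded change of conductances can destroy the Liouville property of a random walk. Chassaing and Mairesse (2011) and Jahnel and Külske (2014) found non-ergodic systems with a unique stationary measure, using dynamics built to be irreversible. We know of no published example of two uniformly positive, finite-range stochastic Ising models with the same potential of which only one is ergodic.

This paper gives such an example. The potential splits into finite pieces which do not interact, so equilibrium carries no information between them. We let the speed of certain spins depend slightly on a spin in an adjacent piece. Such a contact transmits no constant signal, but it does transmit a very weak copy of an oscillating one. Each piece amplifies what it receives and raises its frequency, and an oscillation imposed arbitrarily far away therefore reaches the origin at a fixed amplitude.

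## 2 BACKGROUND

**Notation.** For a spin configuration $\sigma$, we write $\sigma^x$ for $\sigma$ with the spin at $x$ flipped. Total variation distance and relative entropy are denoted by $\mathrm{TV}$ and $\mathrm{KL}$. If $y$ has period $P$ and $\omega\in(2\pi/P)\mathbb Z$, then $\hat y(\omega)=P^{-1}\int_0^Py(t)e^{-i\omega t}dt$. The letter $C$ and the symbol $O(\cdot)$ involve absolute constants only. In particular, they do not depend on the scales $R$ and $T$ introduced below.

### 2.1 Stochastic Ising Models and Ergodicity

Let $J_{xy}=J_{yx}\ge0$, for distinct $x,y\in\mathbb Z^d$, be bounded couplings of finite range, and put $H_x(\sigma)=\sum_yJ_{xy}\sigma_y$ for $\sigma\in\{-1,1\}^{\mathbb Z^d}$. We consider the generators

$$
\mathcal Lf(\sigma)=\sum_xc_x(\sigma)\big(f(\sigma^x)-f(\sigma)\big),\qquad c_x(\sigma)=\gamma_x(\sigma)\,\frac{1-\sigma_x\tanh H_x(\sigma)}2. \tag{1}
$$

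The *speeds* $\gamma_x$ have finite range and are bounded away from zero and infinity, and $\gamma_x$ does not depend on $\sigma_x$. Thus site $x$ is resampled from its conditional Gibbs law at rate $\gamma_x$, and every Gibbs measure is reversible. The choice $\gamma\equiv1$ is the *heat-bath dynamics*.

A model is *ergodic* if it has a unique stationary measure and converges weakly to it from every initial law. A probability measure $\nu$ is stationary if and only if $\nu(\mathcal Lf)=0$ for every local function $f$ (Liggett, 1985, Chapter I).

An external field $h$ at $x$ is added to $H_x$ in (1). For the heat-bath dynamics, using common clocks and uniform variables gives a coupling which is monotone in the initial configuration and in the fields. We also use the censoring inequality of Peres and Winkler (2013): in a finite ferromagnet with constant fields, started from all plus, deleting some heat-bath updates from a fixed sequence makes the final law stochastically larger. The symmetric statement holds from all minus.

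### 2.2 Relative Entropy of Spin Trajectories

Consider two spin-flip processes on a finite set, with the same initial state and path laws $\mathbb P$ and $\mathbb Q$ on a bounded time interval. Suppose that their predictable flip intensities $c_x$ and $q_x$ are bounded away from zero and infinity. Then

$$
\mathrm{KL}(\mathbb P\|\mathbb Q)=\mathbb E_{\mathbb P}\int\sum_x\Big(c_x\log\frac{c_x}{q_x}-c_x+q_x\Big)dt\le\mathbb E_{\mathbb P}\int\sum_x\frac{(c_x-q_x)^2}{q_x}\,dt. \tag{2}
$$

If only some spins are observed, their intensities in their own filtration are the conditional expectations of the original intensities. Both facts are standard (Brémaud, 1981, Chapters II and VI).

The right-hand side of (2) is a discrete analogue of a Fisher divergence: it is quadratic in local differences and is averaged under only one of the two laws. We use it on subsystems. The noise of an unobserved neighbour is then averaged out before the square is taken.

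## 3 METHODOLOGY

We first state the main result, and then develop the parts from which the example is built.

### 3.1 Sensitivity of Ergodicity to the Rates

**Theorem 1 (Ergodicity is not determined by the potential).** *Let $d\ge10^6$ and $\varepsilon\in(0,1)$. There exist finite-range couplings $0\le J_{xy}\le3$ on $\mathbb Z^d$ and speeds*

$$
\gamma_x(\sigma)=1+\eta_x\sigma_{x'},\qquad 0\le\eta_x\le\varepsilon,\qquad \lim_{|x|\to\infty}\eta_x=0,
$$

*where $x'\ne x$ and $\sup_x|x-x'|<\infty$, with the following properties.*

1. *All components of the graph $\{\{x,y\}:J_{xy}>0\}$ are finite. The Gibbs measure $\mu$ is unique, and the heat-bath dynamics is ergodic.*
2. *The dynamics with speeds $\gamma$ has a stationary measure $\nu\neq\mu$. It is therefore not ergodic.*

The proof is completed in Appendix A.7.

### 3.2 Cascades of Weakly Coupled Modules

A *module* is a finite set of spins with its own couplings and speeds, a number of distinguished *input* spins, and one *output* spin $o$. Suppose that continuous time-dependent fields act on the inputs. We say that the module *tracks* a signal $m:\mathbb R\to[-1,1]$, with window $W$ and accuracy $\rho$, if

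$$
|\mathbb E\,o(t)-m(t)|\le\rho
$$

for every $t$ and every initial configuration at time $t-W$.

A *cascade* has layers $0,\dots,I$. Layer $0$ is a single module, and each module of layer $i$ has $K_i$ inputs. For $i<I$, each of these inputs has its own module $g$ in layer $i+1$, and is coupled to the output $o_g$ with strength $\kappa_ia_g$. Here $\kappa_i\in[0,1]$, and $a_g\in[0,1]$ is called a *weight*. The inputs of layer $I$ receive prescribed continuous fields. We write $N_i$ for the number of modules in layer $i$, and set $\kappa_{-1}=\kappa_I=0$.

Each coupling acts in both directions. We want to compare the cascade with an idealisation in which deterministic signals travel only towards layer $0$.

**Assumption 1.**

- The flip rates are bounded above and below by positive absolute constants.
- Each module $g$ has a continuous *nominal signal* $m_g:\mathbb R\to[-1,1]$. The *nominal field* at an input of layer $i<I$ coupled to $g$ is $\kappa_ia_gm_g$. In layer $I$, it is the prescribed field.
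- Each module of layer $i$, run alone in its nominal fields, tracks its nominal signal with window $W_i$ and accuracy $\rho_i$.

By Doeblin's condition, there is a unique Markov process indexed by $t\in\mathbb R$ with the rates of the cascade. Let $\mathcal F^i_t$ be generated by the trajectories of layers $0,\dots,i$ up to time $t$, with $\mathcal F^{-1}_t$ trivial. Put $e_{I+1}=0$ and

$$
e_i^2=\sup_t\frac1{N_i}\sum_{g\text{ in layer }i}\mathbb E\Big[\big(\mathbb E[o_g(t)\mid\mathcal F^{i-1}_t]-m_g(t)\big)^2\Big].
$$

**Theorem 2 (Feed-forward approximation).** *Under Assumption 1, for $0\le i\le I$,*

$$
e_i^2\le2\rho_i^2+CW_i\Big(\kappa_{i-1}^2+K_i\kappa_i^2\big(e_{i+1}^2+\kappa_i^2\big)\Big). \tag{3}
$$

Appendix A.1 contains the proof. Bounding the entropy of a subsystem through conditional expectations of the next one is an idea from the theory of propagation of chaos (Lacker, 2023). The useful feature of (3) is that $K_i\kappa_i^2$ is multiplied by a second small quantity. It may therefore be large, which is what amplification requires.

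### 3.3 Trees of Wires

Fix $M=413600$. Let $R$ be a power of two, larger than an absolute constant, and put

$$
T=R^{40},\qquad \ell=3MR,\qquad w=\lceil\log_2\ell\rceil .
$$

We call $T$ the *scale*. Every module of scale $T$ will have window $T^2$.

A *wire* is the grid $\{0,\dots,\ell\}\times\{-w,\dots,w\}$ with nearest-neighbour couplings equal to $3$. Its output is $(0,0)$ and its input is $(\ell,0)$.

For $p\in\{170,5000\}$, let $b=16^p$ and $\beta=1/(4\sqrt b)$. The *tree of type $p$* has one wire for each vertex of the rooted $b$-ary tree of depth $\log_{16}T$. The output of each non-root wire is coupled with strength $\beta$ to the input of its parent, and all speeds are one. The output of this module is that of the root wire. Its $T^p$ inputs are those of the leaf wires.

**Proposition 1 (Mixing time and gain).** *The tree of type $p$ has the following properties.*

1. *In constant input fields from $[-1,1]$, its law at time $T$ is within total variation distance $1/16$ of equilibrium, from every initial configuration.*
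2. *If all inputs receive the field $h\in[0,1]$, the equilibrium mean of the output is at least $\frac38\min(T^{p/2-1}h,1)$.*

See Appendix A.2. The gain is thus a high power of the mixing time. This relies on the fact that Ising models on trees can relax quickly while being sensitive to their boundary (Berger et al., 2005). The wires allow us to place such a tree in $\mathbb Z^d$.

### 3.4 Three Operations on Periodic Signals

Call a frequency $\omega$ *admissible at scale $T$* if $T^{-8}/100\le\omega\le100\,T^{-8}$. The first operation turns a tiny sinusoid into a signal of order one with steep edges.

**Proposition 2 (Amplifier).** *Let $\omega$ be admissible at scale $T$. In the common input field $T^{-2494}\sin\omega t$, the tree of type $5000$ tracks a $2$-Lipschitz signal $y$ with accuracy $2^{1-T}$. This signal satisfies*

$$
y(t+\pi/\omega)=-y(t),\qquad y\ge\tfrac14\ \text{ on }[T^4,\pi/\omega-T^4].
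$$

Steep edges force the presence of high harmonics. The second operation isolates one of them by averaging shifted copies of the signal.

**Proposition 3 (Filter).** *Let $y$ be the signal of Proposition 2 at scale $T^2$, for a frequency $\omega'$ admissible at that scale. Some integer multiple $\omega$ of $\omega'$ is admissible at scale $T$ and has the following property. For every $s$, there are weights $a_j\in[0,1]$ and shifts $s_j$ such that the tree of type $170$ and scale $T$, in the input fields $T^{-500}a_jy(t-s_j)$, tracks $T^{-510}\sin\omega(t-s)$ with accuracy $T^{-654}$.*

The third operation carries a sinusoid between two spins which have no coupling. The *differentiator* of scale $T$ consists of an input spin $u$ and an output spin $v$, with coupling zero and speeds

$$
\gamma_u=1+v/T,\qquad\gamma_v=1+u/T. \tag{4}
$$

**Proposition 4 (Differentiator).** *Let $\omega$ be admissible at scale $T$. For every $s$, there are $a\in[0,1]$ and $s'$ such that the differentiator, in the input field $aT^{-1170}\sin\omega(t-s')$, tracks $T^{-1181}\sin\omega(t-s)$ with accuracy $T^{-2000}$.*

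These propositions are proved in Appendices A.3–A.5. The speeds (4) are the only ones in the construction which differ from one.

## 4 THE COUNTEREXAMPLE AND ITS INTERPRETATION

### 4.1 Assembling the Cascade

Let $R_0$ be a sufficiently large power of two, and put $R_{k+1}=R_k^2$ and $T_k=R_k^{40}$. Block $k\ge0$ consists of the following three layers, all of scale $T=T_k$.

| Layer $i$ | Module | $K_i$ | $\kappa_i$ | Nominal signal | $\rho_i$ |
|---|---|---|---|---|---|
| $3k$ | amplifier | $T^{5000}$ | $T^{-1313}$ | $y_k(t-s)$ | $2^{1-T}$ |
| $3k+1$ | differentiator | $1$ | $T^{-660}$ | $T^{-1181}\sin\omega_k(t-s)$ | $T^{-2000}$ |
| $3k+2$ | filter | $T^{170}$ | $T^{-500}$ | $T^{-510}\sin\omega_k(t-s)$ | $T^{-654}$ |

The shift $s$ varies from module to module.

**Proposition 5 (Transmission over any number of layers).** *For every $n\ge1$, the cascade with layers $0,\dots,3n$ admits weights, and prescribed fields of a common period $P_n$, such that the output $o$ of layer $0$ satisfies*

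$$
\frac1{P_n}\int_0^{P_n}\big(\mathbb E\,o(t)\big)^2dt\ge\frac1{50}.
$$

The proof is given in Appendix A.6. To obtain Theorem 1, we drive two independent copies of the cascade with the same fields, average their joint law over a period, and let $n\to\infty$. The driving fields disappear to infinity, but the two outputs remain correlated. Under the Gibbs measure they are independent.

### 4.2 Strength of the Result

The Dirichlet forms $\mathcal E_\gamma(f)=-\mu(f\mathcal Lf)$ of the two models in Theorem 1 satisfy

$$
(1-\varepsilon)\,\mathcal E_1\le\mathcal E_\gamma\le(1+\varepsilon)\,\mathcal E_1 .
$$

Consequently, ergodicity cannot be characterised by any property of the Gibbs specification. Nor can it be characterised by any functional inequality which is preserved under equivalence of Dirichlet forms.

The example also marks the limits of two of the results in Section 1. For a ferromagnet, attractiveness of the rates cannot be dropped from the equivalence between uniqueness and ergodicity, even when it fails by an amount that vanishes at infinity. Moreover, $\mu$ is a product over finite blocks. The ergodicity theorem for Bernoulli measures therefore does not extend to inhomogeneous systems whose independent blocks have unbounded size.

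## 5 CONCLUSION

We have shown that two stochastic Ising models with the same bounded, finite-range potential and almost identical rates can have different sets of stationary measures, and that only one of them need be ergodic.

The construction has two limitations. It loses a power of the distance in each block, and needs a high dimension to make up for the loss. We have not optimised the exponents, and we make no claim for $3\le d<10^6$. In dimensions one and two, a non-Gibbs stationary measure is excluded by Holley and Stroock (1977). The couplings are also spatially inhomogeneous, and the corresponding question for translation-invariant potentials is not settled here.

# Supplementary Materials

Appendix A proves Theorem 2 and Propositions 1–5 in turn, and then deduces Theorem 1. Throughout, $R$ is large enough for an absolute constant to be absorbed into one factor of $T$.

## A Proofs of Theoretical Results

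### A.1 Proof of Theorem 2

Fix $i$ and $t$, and put $t_0=t-W_i$. Let $\mathbb P$ be the conditional law, given $\mathcal F^i_{t_0}$, of the trajectory of layers $0,\dots,i$ on $[t_0,t]$.

Define a second law $\mathbb Q$, started from the same configuration at $t_0$. Delete the couplings between layers $i-1$ and $i$, and run every module of layer $i$ alone in its nominal fields. Under $\mathbb Q$, these modules are independent of each other and of the lower layers.

We compare the intensities in the filtration $\mathcal F^i$. They differ for two reasons.

- **Deleted couplings.** These change the rates of at most $2N_i$ spins, each by at most $C\kappa_{i-1}$.
- **Inputs of layer $i<I$.** Let $x$ be an input coupled to $g$. Its rate at time $r$ is a smooth function of $\kappa_ia_go_g(r)$, whose other arguments are $\mathcal F^i_r$-measurable. Expand this function to first order at zero and take the conditional expectation. The intensities under $\mathbb P$ and $\mathbb Q$ then differ by at most
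$$
C\kappa_i\big|\mathbb E[o_g(r)\mid\mathcal F^i_r]-m_g(r)\big|+C\kappa_i^2 .
$$

There are $N_iK_i=N_{i+1}$ such inputs. Hence (2) gives

$$
\mathbb E\,\mathrm{KL}(\mathbb P\|\mathbb Q)\le CW_iN_i\Big(\kappa_{i-1}^2+K_i\kappa_i^2(e_{i+1}^2+\kappa_i^2)\Big). \tag{5}
$$

Let $\mathcal G=\mathcal F^i_{t_0}\vee\mathcal F^{i-1}_t$. Use the chain rule to condition on the trajectory of the lower layers, and then the superadditivity of relative entropy with respect to a product measure. With Pinsker's inequality, this yields

$$
\sum_{g\text{ in layer }i}\mathbb E\Big[\big(\mathbb E[o_g(t)\mid\mathcal G]-\mathbb E_{\mathbb Q}\,o_g(t)\big)^2\Big]\le2\,\mathbb E\,\mathrm{KL}(\mathbb P\|\mathbb Q).
$$

By Assumption 1, $|\mathbb E_{\mathbb Q}\,o_g(t)-m_g(t)|\le\rho_i$ for every initial configuration. We may therefore replace $\mathbb E_{\mathbb Q}\,o_g(t)$ by $m_g(t)$, using $(a+b)^2\le2a^2+2b^2$. Jensen's inequality then replaces $\mathcal G$ by the smaller $\sigma$-field $\mathcal F^{i-1}_t$. Dividing by $N_i$ and using (5) proves (3). ∎

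### A.2 Proof of Proposition 1

**Step 1: Correlation along a wire.** We show by Peierls' argument that the two ends of an isolated wire have correlation $\theta\ge1/2$.

If the ends disagree, they are separated by a minimal edge cut made of disagreeing edges. Flipping one side shows that a given cut with $j$ edges has this property with probability at most $e^{-6j}$. By planar duality, the cut is a self-avoiding path or circuit of $j$ dual edges, and it crosses an edge of the middle row.

If $j\ge w$, there are at most $\ell\le2^j$ choices for that edge. If $j<w$, the edge lies within distance $j$ of an end. Indeed, the cut would otherwise be an interior circuit, which encloses neither end. In both cases there are at most $4^j$ choices, and each extends to at most $j3^{j-1}\le6^j$ cuts. The ends thus disagree with probability at most $\sum_{j\ge1}(24e^{-6})^j<1/4$.

**Step 2: The gain.** By spin-flip symmetry, summing out all spins of a wire except its ends leaves an Ising bond with correlation $\theta$. Let $x_j$ be the effective field which the descendants exert on the input of a wire at height $j$ above the leaves, with $x_0=h$. The usual tree recursion and the bound $\tanh x\ge\frac34\min(x,1)$ give

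$$
x_{j+1}=b\operatorname{artanh}(\theta\tanh\beta\,\tanh x_j)\ge\frac{\sqrt b}{16}\min(x_j,1).
$$

At the root, $j=\log_{16}T$ and $(\sqrt b/16)^j=T^{p/2-1}$. The output has mean $\theta\tanh x_j$, which proves part 2.

**Step 3: Relaxation of a wire.** Consider one wire, with $V$ sites, in constant fields bounded by an absolute constant. Let $\pi$ be its equilibrium law. We use canonical paths (Jerrum and Sinclair, 1989), as in Berger et al. (2005).

Order the sites column by column, so that at most $2w+2$ edges leave any initial segment. Pass from $\sigma$ to $\sigma'$ by changing spins in this order. Suppose that the path uses the transition $\zeta\to\zeta^x$, and let $\bar\zeta$ agree with $\sigma$ before $x$ and with $\sigma'$ from $x$ onwards. Given $(\zeta,x)$, the configuration $\bar\zeta$ determines $(\sigma,\sigma')$, and

$$
\pi(\sigma)\pi(\sigma')\le e^{12(2w+2)}\pi(\zeta)\pi(\bar\zeta).
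$$

Cauchy–Schwarz along the paths bounds the relaxation time by $CVe^{24w}\le CR^{36}$. Also $\min\pi\ge e^{-CV}$. After time $R^{39}$, the wire is therefore within total variation distance $e^{-R}$ of $\pi$, from any start.

**Step 4: Relaxation of the tree.** First consider an ideal chain with $R$ phases. It resamples, from their conditional equilibrium laws, all wires of even depth and all wires of odd depth alternately.

Changing the field at one spin by $2\beta$ changes the law of a wire by at most $\beta$ in total variation. Couple two ideal chains optimally at each resampling, and let $q_v$ be the probability that they differ on wire $v$. After $v$ is resampled,

$$
q_v\le\beta\sum_{u\sim v}q_u .
$$

We use a weighted norm, as in Hayes (2006). Since $2\beta\sqrt b=1/2$, the quantity $\max_vb^{\operatorname{depth}(v)/2}q_v$ is at least halved every two phases. At the end, $q_v\le2^{-R/2}T^{p/2}$ for all $v$.

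Now divide $[0,T]$ into $R$ phases of length $R^{39}$, and censor the heat-bath dynamics so that only wires of the appropriate parity move in each phase. By Step 3, this can be coupled to the ideal chain with failure probability at most $e^{-R}$ per wire and phase. The censoring inequality then gives, for the uncensored chains started from all plus and all minus,

$$
\mathbb P^+(\sigma_x(T)=1)-\mathbb P^-(\sigma_x(T)=1)\le2^{-R/2}T^{p/2}+4RT^pe^{-R}.
$$

By the monotone coupling, the distance to equilibrium from any start is at most the sum of these differences over $x$. The number of sites is polynomial in $R$, so this sum is less than $1/16$. ∎

### A.3 Proof of Proposition 2

On an interval of length $T$, the field differs from its initial value by at most $100\,T^{-2501}$. By (2), the relative entropy between the true chain and the chain with frozen field is at most

$$
C\cdot T\cdot T^{5000}\cdot T^{-5002}=C/T .
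$$

By Pinsker's inequality and Proposition 1, any two initial configurations lead to laws at distance at most $1/8+CT^{-1/2}\le1/2$. Iterating, the distance after time $T^2$ is at most $2^{-T}$.

Let $y(t)$ be the output mean of the unique chain indexed by $\mathbb R$. The module tracks $y$ with accuracy $2^{1-T}$. The flip rates are at most one, so $|y'|\le2$. Uniqueness and spin-flip symmetry give $y(t+\pi/\omega)=-y(t)$.

If $t\in[T^4,\pi/\omega-T^4]$, then $\sin\omega r\ge T^{-5}$ for $r\in[t-T,t]$. The field is thus at least $T^{-2499}$ on that interval. Monotonicity and both parts of Proposition 1 give $y(t)\ge\frac38-\frac18=\frac14$. ∎

### A.4 Proof of Proposition 3

**Step 1: Choice of the harmonic.** Put $\tau=T^8$. We have $|y|\le1$, with $y\ge1/4$ on $[\tau,3\tau]$ and $y\le-1/4$ on $[-3\tau,-\tau]$.

The Fejér kernel $F_\lambda(t)=(1-\cos\lambda t)/(\pi\lambda t^2)$ is a probability density with Fourier transform $(1-|\xi|/\lambda)_+$. Its mass outside $[-\tau,\tau]$ is at most $4/(\pi\lambda\tau)$. For $\lambda=100/\tau$, the function $z=F_\lambda*y$ therefore satisfies $z(2\tau)-z(-2\tau)\ge0.46$.

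Put $\lambda'=1/(100\tau)$ and $z_0=(2F_{2\lambda'}-F_{\lambda'})*z$. This function is bounded by $3$ and has frequencies at most $2\lambda'$. By Bernstein's inequality, it changes by at most $0.24$ between $-2\tau$ and $2\tau$. Hence $\|z-z_0\|_\infty\ge0.11$.

The trigonometric polynomial $z-z_0$ has at most $200/(\omega'\tau)$ terms. Their frequencies $\xi$ satisfy $\lambda'<|\xi|<\lambda$, and their coefficients are bounded by $|\hat y(\xi)|$. Some admissible multiple $\omega$ of $\omega'$ thus has

$$
|\hat y(\omega)|\ge\omega'\tau/2000\ge T^{-9}. \tag{6}
$$

**Step 2: Linear response.** Write $K=T^{170}$, $\kappa=T^{-500}$ and $W=T^2$, and consider any input fields with $|h_j|\le\kappa$. Over time $T$, the chain can be coupled to the zero-field chain with failure probability $O(K\kappa T)$. As in Appendix A.3, it follows that the initial law at time $t-W$ affects $\mathbb E\,o(t)$ by at most $2^{1-T}$. We may therefore start from the zero-field equilibrium $\pi$, for which $\pi(o)=0$.

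In the operator norm on bounded functions, the generator at time $r$ is $\mathcal L_0+\sum_jh_j(r)B_j+O(K\kappa^2)$, where

$$
B_jf(\sigma)=-\tfrac12\sigma_j\operatorname{sech}^2(H_j(\sigma))\big(f(\sigma^j)-f(\sigma)\big).
$$

Tree automorphisms act transitively on the inputs, so $\pi(B_je^{r\mathcal L_0}o)$ does not depend on $j$. Denote it by $G(r)/K$. With $\bar h=K^{-1}\sum_jh_j$, Duhamel's formula gives

$$
\mathbb E\,o(t)=\int_0^WG(r)\,\bar h(t-r)\,dr+O\big((K\kappa W)^2\big),\qquad (K\kappa W)^2=T^{-656}. \tag{7}
$$

The function $e^{r\mathcal L_0}o$ is increasing in $\sigma$, so $G\ge0$. Applying (7) to the constant field $\kappa$ and using part 2 of Proposition 1 shows that $\chi=\int_0^WG\ge1$. Since $\omega W\le100\,T^{-6}$, the number $\Gamma=\int_0^WG(r)e^{-i\omega r}dr$ satisfies $|\Gamma|\ge\chi/2$.

**Step 3: Choice of the weights.** Let $P=2\pi/\omega'=O(T^{16})$, and set

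$$
s_j=\frac{jP}K,\qquad a_j=\frac\alpha2\big(1+\cos(\omega s_j+\phi)\big),\qquad\alpha=\frac{2T^{-10}}{|\hat y(\omega)\,\Gamma|},
$$

for $1\le j\le K$. By (6), $\alpha\le\alpha\chi\le4/T$, so $a_j\in[0,1]$.

Take $h_j(t)=\kappa a_jy(t-s_j)$. The signal $y$ is Lipschitz and has mean zero, so comparing the sum with an integral gives

$$
\bar h(t)=\frac{\kappa\alpha}2\operatorname{Re}\big(\hat y(\omega)e^{i(\omega t+\phi)}\big)+O(\kappa\alpha P/K).
$$

In (7), the first term produces a sinusoid of amplitude $\kappa T^{-10}=T^{-510}$, and we choose $\phi$ to obtain the required phase. The second contributes $O(\kappa\alpha\chi P/K)=O(T^{-655})$. The total error is at most $T^{-654}$. ∎

### A.5 Proof of Proposition 4

Write $\eta=1/T$, and let $h(t)$ be the input field, with $|h|\le T^{-1170}$. From (1) and (4),

$$
\mathcal Lu=(1+\eta v)(\tanh h-u),\qquad\mathcal Lv=-(1+\eta u)v,\qquad\mathcal L(uv)=v\,\mathcal Lu+u\,\mathcal Lv .
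$$

The vector $X=(\mathbb Eu,\mathbb Ev,\mathbb E[uv])^\top$ therefore solves

$$
X'=-\begin{pmatrix}1&0&\eta\\0&1&\eta\\ \eta&\eta&2\end{pmatrix}X+\tanh h\begin{pmatrix}1\\0\\ \eta\end{pmatrix}+X_2\tanh h\begin{pmatrix}\eta\\0\\1\end{pmatrix}.
$$

The matrix is symmetric, with eigenvalues at least $1/2$. After time $T$, we thus have $|X|=O(T^{-1170})$ from any start. From then on, dropping the last term and replacing $\tanh h$ by $h$ changes the equation by $O(T^{-2340})$. At the end of a window of length $T^2$, the vector $X$ is within $O(T^{-2340})$ of the periodic solution of the resulting linear system.

For the forcing $h=e^{zt}$, solving this linear system gives $X_2=D(z)e^{zt}$, where

$$
D(z)=\frac{-\eta^2z}{(1+z)\big((1+z)(2+z)-2\eta^2\big)} .
$$

For admissible $\omega$, we have $|D(i\omega)|\ge\eta^2\omega/3\ge T^{-11}$. Take $a=T^{-11}/|D(i\omega)|$, and choose $s'$ to compensate for the argument of $D(i\omega)$. ∎

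### A.6 Proof of Proposition 5

**Frequencies.** Put $\omega_n=T_n^{-8}$, and let $y_n$ be the signal given by Proposition 2 at scale $T_n$. For $k=n-1,\dots,0$, obtain $\omega_k$ from $y_{k+1}$ by Proposition 3, and then $y_k$ from $\omega_k$ by Proposition 2. All these frequencies are integer multiples of $\omega_n$. We take $P_n=2\pi/\omega_n$.

**Weights and shifts.** These are assigned outwards from layer $0$, whose nominal signal is $y_0(t)$. Suppose that an amplifier of block $k<n$ has nominal signal $y_k(t-s)$. Give each of its differentiators weight one and nominal signal $T_k^{-1181}\sin\omega_k(t-s)$. The amplifier's nominal field is then $T_k^{-2494}\sin\omega_k(t-s)$, as Proposition 2 requires.

Proposition 4 now supplies the weight and shift of the filter attached to each differentiator. Proposition 3 supplies those of the amplifiers attached to each filter. In the last layer, an amplifier with shift $s$ receives the prescribed field $T_n^{-2494}\sin\omega_n(t-s)$.

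Degrees and couplings are bounded by absolute constants. Assumption 1 therefore holds, with the accuracies listed in Section 4.1.

**Errors.** We prove $e_{3k}^2\le T_k^{-240}$ by downward induction. For $k\ge1$, note that $\kappa_{3k-1}^2=T_{k-1}^{-1000}=T_k^{-500}$. The case $k=n$ then follows from (3), since $\kappa_I=0$.

Let $k<n$ and $T=T_k$. The induction hypothesis reads $e_{3k+3}^2\le T^{-480}$. Applying (3) three times, with $CW_i\le T^3$, gives

$$
\begin{aligned}
e_{3k+2}^2&\le2T^{-1308}+T^3\big(T^{-1320}+T^{-830}(T^{-480}+T^{-1000})\big)\le T^{-1306},\\
e_{3k+1}^2&\le2T^{-4000}+T^3\big(T^{-2626}+T^{-1320}(T^{-1306}+T^{-1320})\big)\le T^{-2622},\\
e_{3k}^2&\le2^{3-2T}+T^3\big(T^{-500}+T^{2374}(T^{-2622}+T^{-2626})\big)\le T^{-240}.
\end{aligned}
$$

In particular, $|\mathbb E\,o(t)-y_0(t)|\le T_0^{-120}\le1/20$ for every $t$. By Proposition 2, $|y_0|\ge1/4$ during at least half of each period. The average of $(\mathbb E\,o(t))^2$ is therefore at least $\frac12\cdot\frac1{25}$. ∎

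### A.7 Proof of Theorem 1

Take $R_0$ large enough that $1/T_0\le\varepsilon$, and consider all layers of the cascade.

**Step 1: Embedding in $\mathbb Z^d$.** Call a wire or a differentiator a *unit*. The units form a rooted tree in which each vertex has at most $B=16^{5000}$ children. Units in the same generation are of the same kind and scale. A generation in block $k$ has at most

$$
\prod_{j\le k}T_j^{5170}\le T_k^{10340}=R_k^M
$$

units. We can thus give them distinct addresses $A(v)\in\{0,\dots,R_k-1\}^M$. A differentiator is the only child of its parent, and keeps the parent's address.

For a wire $v$ with parent $u$, form a path in $\mathbb Z^M\times\mathbb Z^M\times\mathbb Z$ by joining the points

$$
(A(u),0,0),\quad(A(u),A(v),0),\quad(A(v),A(v),0),\quad(A(v),0,0)
$$

with shortest lattice paths. For the root, read $A(u)=A(v)$. This takes at most $\ell=3MR_k$ steps. Extend it to exactly $\ell$ steps by going out and back along the last coordinate, pausing once if necessary. Denote the resulting path by $\psi_v$.

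If $v$ is in generation $r$, map its site $(i,j)$ to $(\psi_v(i),j,r)\in\mathbb Z^{2M+3}$. Map both spins of a differentiator $v$ in generation $r$ to $(A(v),0,0,0,r)$. Spins which interact through a coupling or a speed have images at distance at most one.

Within a generation, a point on the first leg of a path determines the parent $u$. A point on any of the other parts determines $v$. Each lattice point therefore has at most $B+5$ preimages.

Take two copies of the cascade. Dilate one coordinate by $2(B+5)$, and use the new positions to separate preimages. This embeds both copies injectively, with finite range, in $\mathbb Z^{2M+3}\subset\mathbb Z^d$. Unused sites have no couplings and speed one. The speeds (4) have the form required in the theorem, and $\eta_x\to0$ because each block is finite.

**Step 2: Passage to the limit.** For each $n$, give both copies the weights of Proposition 5, with weights zero beyond layer $3n$. Let $\mathcal L_n$ be the corresponding generator on $\mathbb Z^d$, without external fields.

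Let $\pi^n_t$ be the law at time $t$ of two independent copies of the driven cascade, with independent fair spins at all other sites. By uniqueness of the process indexed by $\mathbb R$, this law has period $P_n$. Put

$$
\nu_n=\frac1{P_n}\int_0^{P_n}\pi^n_t\,dt .
$$

If $f$ is local and $n$ is large, then $f$ depends on no spin in layer $3n$ or beyond. Hence $\frac{d}{dt}\pi^n_t(f)=\pi^n_t(\mathcal L_nf)$, and integrating over a period gives $\nu_n(\mathcal L_nf)=0$. Writing $o$ and $o'$ for the outputs of the two copies, Proposition 5 also gives $\nu_n(oo')\ge1/50$.

Pass to a subsequence along which every weight converges and $\nu_n$ converges weakly to some $\nu$. The limiting weights define the couplings $J$ and the generator $\mathcal L$. For each local $f$, the functions $\mathcal L_nf$ converge uniformly to $\mathcal Lf$. Thus $\nu(\mathcal Lf)=0$, so $\nu$ is stationary, and

$$
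\nu(oo')\ge1/50 .
$$

**Step 3: Comparison with the heat-bath dynamics.** The two spins of a differentiator have no coupling, and every third layer consists of differentiators. All components of the interaction graph are therefore finite. The only Gibbs measure is the product $\mu$ of their finite-volume Gibbs measures.

Under the heat-bath dynamics, the components evolve as independent, irreducible, finite Markov chains. This dynamics converges to $\mu$ from every initial law, which proves part 1.

Finally, $o$ and $o'$ lie in different components, so $\mu(oo')=0$ by spin-flip symmetry. Hence $\nu\ne\mu$. Both measures are stationary for the dynamics with speeds $\gamma$, which proves part 2. ∎
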